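\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{sectsty}
\usepackage{overcite}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tO}{\mathsf{O}}
\newcommand{\tU}{\mathsf{U}}
\newcommand{\tF}{\mathsf{F}}
\newcommand{\tD}{\mathsf{D}}
\theoremstyle{plain}
\newtheorem*{theor}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\sectionfont{\normalsize\bf}
\subsectionfont{\normalsize\bf}
\makeatletter\renewcommand\@biblabel[1]{$^{#1}$}\makeatother

\begin{document}

\title{On the failure of the zero-entropy-density conjecture\\ and the entropy asymptotics of pure states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S_N$ be the von Neumann entropy of $N$ consecutive spins in a
translation-invariant pure state of a spin chain. According to the
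zero-entropy-density conjecture, $S_N/N$ tends to zero. Farkas and
Zimbor\'as showed that $S_N$ can exceed any sublinear sequence. Here the
conjecture is disproved, and the possible growths of $S_N$ are determined up
to a bounded error. On a chain with $d\ge2$ levels per site, a nondecreasing
concave sequence $f_N$ of asymptotic slope $s$ equals $S_N+O(1)$ for some
such state if and only if either $f_N$ is bounded, or $s<\log d$ and $f_N-sN$
is unbounded. The states are built explicitly from stationary random
processes. We also exhibit a nearest-neighbor spin-1 Hamiltonian having a
translation-invariant pure ground state of entropy density $\frac23\log2$.
\end{abstract}

\section{INTRODUCTION}

A pure state of an infinite quantum spin chain usually has mixed local
restrictions. If the state is translation-invariant, the entanglement of $N$
consecutive spins with the rest is measured by their entropy $S_N$. This
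sequence is nondecreasing and concave, so the entropy density
$s=\lim S_N/N$ exists.\cite{BR} The zero-entropy-density conjecture asserts
that purity forces $s=0$.

Fannes, Haegeman, and Mosonyi\cite{FHM} showed that pure quasifree states
have $s=0$, and that their entropy can exceed any sublinear power. Farkas and
Zimbor\'as\cite{FZ} replaced the power by an arbitrary sublinear sequence,
and later treated higher-dimensional lattices.\cite{FZ2} Reference
\citeonline{FZ} ends with three questions: whether the conjecture holds,
whether a sublinear growth can be matched rather than just exceeded, and
whether ground states of local interactions can have faster than logarithmic
growth. Recently Liu and Yi\cite{LY} constructed pure states, with 16 levels
per site, whose entropy grows like $\log N$, $\sqrt{\log N}$, $\log\log N$,
nearly like a power, or arbitrarily slowly. Liu and van Luijk\cite{LvL} proved
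that $s=0$ is equivalent to Haag duality for half-chains. Proofs of the
duality\cite{KMSW,Mo1} and of the conjecture\cite{Mo2} have been announced,
but Ref.~\citeonline{LvL} regards both as open. Large entropies are known in
ground states of finite chains,\cite{Irani,MS} and in a maximally mixed
ground state of an infinite chain,\cite{FN} but these results do not provide
a translation-invariant pure state with $s>0$.

In this paper we show that the conjecture is false, and we find all possible
sequences $S_N$ up to a bounded error, for every site dimension $d\ge2$.
Besides monotonicity and concavity there are only two restrictions: $s<\log d$,
and $S_N-sN\to\infty$ if $s>0$. This settles the first two questions. An
elementary example answers the third one, provided that the ground state is not
required to be unique.

The mechanism is the following. A row of spins in a mixed state is carried by
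particles that cannot pass each other, and the positions of the particles are
put in a coherent superposition. If the serial number of the particle nearest
to the origin has unbounded fluctuations, then no purifying system can tell
which spin is there, and the infinite state is pure. Several ingredients are
borrowed. Square roots of probabilities are used as amplitudes in
Rokhsar--Kivelson states.\cite{RK} The separation of positions from the row of
spins goes back to Ogata and Shiba,\cite{OS} and is familiar from
spin-incoherent Luttinger liquids\cite{SF} and from the $t$--$J_z$
chain.\cite{Rak} The mechanism has a classical relative in the Kolmogorov
property of random walks in random scenery.\cite{Mei} The queue used in
Sec.~\ref{queue} resembles the stack of the colored Motzkin chain.\cite{MS}

Section~\ref{constr} describes the states and gives a purity criterion.
Section~\ref{main} contains the theorem, followed by the ground state example.
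The example needs only Lemma~\ref{pure}(a), and it is the quickest way to see
that the conjecture fails.

\section{PURE STATES FROM STATIONARY PROCESSES}\label{constr}

\subsection{Conventions}

The algebra of the $d$-level chain is $\bigotimes_{\Z}M_d$, its translation is
$\tau$, and ``invariant'' means translation-invariant. We put
$\|a\|_\omega=\omega(a^*a)^{1/2}$, $\eta(t)=-t\log t$, and $S(X)=\Tr\eta(X)$
for positive matrices $X$ of trace at most one. Shannon entropy is denoted by
$H$. A term $O(1)$ is bounded in $N$, with a bound that may depend on all other
data. We use standard entropy inequalities\cite{OP} freely. In particular,
$sN\le S_N\le N\log d$ for invariant states, and pinching $X\mapsto\sum_i
P_iXP_i$ by a resolution of the identity into $n$ projections raises the
entropy of a state by an amount in $[0,\log n]$. Note also that
\begin{equation}\label{eta}
a\log(1/p)\le\eta(a)\le a\log(1/p)+p\qquad(0\le a\le p).
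\end{equation}

An invariant state $\varphi$ is ergodic if
$\|\ell^{-1}\sum_{i<\ell}\tau^i(b)-\varphi(b)\|_\varphi\to0$ for all local $b$.
Clustering states are ergodic. Pure invariant states and product states
cluster,\cite{BR} and so do their tensor products.

A stationary irreducible aperiodic Markov chain $(X_x)_{x\in\Z}$ on a countable
set has a trivial two-sided tail $\bigcap_n\sigma(X_x:|x|>n)$. Indeed, by the
convergence theorem for such chains, the law of a fixed window given
$X_{-n},X_n$ tends in probability to its unconditional law.

A \emph{scale sequence} is a sequence $R$ with $R_1\ge4$ and
$R_{j+1}\ge2R_j$. We write $J_R(N)=\#\{j:R_j\le N\}$. If numbers
$p_j=p_j(N)\in[0,1]$ satisfy $p_j\le CN/R_j$ and $1-p_j\le CR_j/N$, then
comparison with geometric series gives
\begin{equation}\label{scale}
\sum_j\big|p_j-1_{\{R_j\le N\}}\big|=O(1),\qquad
\sum_j\big(\eta(p_j)+\eta(1-p_j)\big)=O(1).
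\end{equation}

\subsection{The construction}

Let $Y=(Y_x)_{x\in\Z}$ be a stationary process on a finite alphabet, some of
whose letters are called \emph{occupied}. Let $\varphi$ be an invariant state
of a $Q$-level chain, with density matrices $\varphi_M$ on the sites
$1,\dots,M$. Our site Hilbert space is $\bigoplus_y\mathfrak k_y$, where
$\mathfrak k_y=\mathbb C^Q$ for occupied letters $y$, and
$\mathfrak k_y=\mathbb C$ otherwise. For a word $y$ with $M$ occupied letters,
let $\iota_y$ be the isometry of $(\mathbb C^Q)^{\otimes M}$ onto
$\bigotimes_x\mathfrak k_{y_x}$ that keeps the order of the factors, and let
$\Pi_y=\iota_y\iota_y^*$.

For a finite interval $\Lambda$, let $M_\Lambda$ be the number of occupied
letters in $Y_\Lambda$, and let $\xi_\Lambda=(Y_{\Lambda^c},M_\Lambda)$. Define
a random isometry and a density matrix by
\[
V_\Lambda=\sum_y\Prob(Y_\Lambda=y\mid\xi_\Lambda)^{1/2}\,\iota_y,\qquad
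\rho_\Lambda=\E\big[V_\Lambda\,\varphi_{M_\Lambda}V_\Lambda^*\big].
\]
Let $a$ be supported in a subinterval $\Delta$, let $u$ be a word on
$\Lambda\setminus\Delta$, and let $L$ count the occupied sites of $\Lambda$ to
the left of $\Delta$. Knowing $\xi_\Lambda$ and $Y_{\Lambda\setminus\Delta}$ is
the same as knowing $\xi_\Delta$, so
\begin{equation}\label{key}
V_\Lambda^*\,\Pi_ua\,V_\Lambda=
\E\big[1_{\{Y_{\Lambda\setminus\Delta}=u\}}\,
\tau^L(V_\Delta^*aV_\Delta)\bigm|\xi_\Lambda\big].
\end{equation}
Summing over $u$ and applying $\E\varphi$ shows that the $\rho_\Lambda$ are
consistent. They define an invariant state $\omega[Y,\varphi]$. We call $Y$
\emph{rigid} if each $M_\Lambda$ is almost surely a function of
$Y_{\Lambda^c}$. If no letter is occupied, then $\varphi$ plays no role,
$V_\Lambda$ is a unit vector, and we write $\omega[Y]$.

\begin{lemma}\label{pure}
\textup{(a)} A state $\omega$ is pure if, for every $a$ in a set spanning the
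local observables and every $\epsilon>0$, there is a self-adjoint contraction
$e$ in the algebra with $\|e-1\|_\omega\le\epsilon$ and
$\|ea-\omega(a)\|_\omega\le\epsilon$.

\textup{(b)} The state $\omega=\omega[Y,\varphi]$ is pure if $Y$ is rigid and
$\E\|V_\Lambda^*aV_\Lambda-\omega(a)\|_\varphi\to0$ for every local $a$, as
$\Lambda=[-n,n]$ increases to $\Z$.

\textup{(c)} The state $\omega[Y]$ is pure if $Y$ has a trivial two-sided tail.
\end{lemma}

\begin{proof}
(a) Let $\Omega$ be the GNS vector and $T$ a contraction in the commutant. Then
\[
|\langle\Omega,Ta\Omega\rangle-\omega(a)\langle\Omega,T\Omega\rangle|
\le|\langle(1-e)\Omega,Ta\Omega\rangle|
+|\langle\Omega,T(ea-\omega(a))\Omega\rangle|\le\epsilon(\|a\|+1).
\]
Hence $T^*\Omega$ is a multiple of $\Omega$. Since $\Omega$ is cyclic, $T$ is
a scalar.

(b) For $\Lambda'\supset\Lambda$, put $e=\sum_u\Pi_ue_u$, where
$e_u=\E[V_\Lambda V_\Lambda^*\mid Y_{\Lambda'\setminus\Lambda}=u]$. Let $\hat e$
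be $e_u$ evaluated at $u=Y_{\Lambda'\setminus\Lambda}$. For $b$ supported in
$\Lambda$ and a scalar $c$, \eqref{key} gives
\[
\|eb-c\|_\omega^2=\E\,\varphi\big(V_\Lambda^*(\hat eb-c)^*(\hat eb-c)V_\Lambda\big).
\]
By rigidity and martingale convergence, $\hat e\to V_\Lambda V_\Lambda^*$ as
$\Lambda'\uparrow\Z$. The right side therefore tends to
$\E\|V_\Lambda^*bV_\Lambda-c\|_\varphi^2$. This is zero for $b=c=1$, and it is
small for $b=a$, $c=\omega(a)$ if $\Lambda$ is large. Now use (a).

(c) By \eqref{key},
$V_\Lambda^*aV_\Lambda=\E[V_\Delta^*aV_\Delta\mid Y_{\Lambda^c}]$. This reverse
martingale tends to $\omega(a)$, so (b) applies.
\end{proof}

\subsection{Changing the site dimension}

Fix an orthonormal basis of a site, and declare some of its elements to be
\emph{heads}. A \emph{cell of size $m$} is a word of length $m-1$, $m$, or
$m+1$ in this basis that has a head in its first position and nowhere else. A
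state is \emph{made of} a set of cells if every basis word of nonzero
probability is part of a concatenation of these cells. The next lemma combines
synchronizing prefixes\cite{Gil} with reversible erasure.\cite{Ben}

\begin{lemma}\label{recode}
Let $\theta<\log d$, and let $m$ be large enough in terms of $\theta$ and $d$.
If a pure invariant state $\omega$ is made of at most $e^{\theta m}$ cells of
size $m$, then the $d$-level chain has a pure invariant state $\omega'$ with
$S_N(\omega')=S_N(\omega)+O(1)$.
\end{lemma}

\begin{proof}
Let $t=\lceil\sqrt m\,\rceil$. Consider words $0^tv$ over $\Z_d$, where $v$ has
the letter $1$ at its end and at the positions $1,t+1,2t+1,\dots$. There are
$d^{\,m-O(\sqrt m)}$ such words of each of the three lengths. So we can give
every cell its own codeword of the same length. In a concatenation of
codewords, $0^t$ occurs exactly where a codeword starts. Thus both the encoding
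$\Psi$ of bi-infinite concatenations of cells and its inverse $\Psi'$ are given
by translation-invariant local rules. Extend these rules arbitrarily to all
sequences, and identify the original basis with a cyclic group. On pairs of
sequences consider the maps
\[
(y,z)\mapsto(y,z+\Psi(y)),\qquad(y,z)\mapsto(y-\Psi'(z),z).
\]
Each is a product of commuting translates of a local permutation gate. So each
defines an automorphism of the double chain that commutes with $\tau$. It
changes the entropy of an interval by $O(1)$, since only the gates straddling
an end of the interval matter. The composition sends $(y,0)$ to $(0,\Psi(y))$
when $y$ is a concatenation of cells. Hence it transforms
$\omega\otimes|0\rangle\langle0|^{\otimes\Z}$ into a state of the form
$|0\rangle\langle0|^{\otimes\Z}\otimes\omega'$, and $\omega'$ is as required.
\end{proof}

\section{PURE STATES REALIZE EVERY ADMISSIBLE ENTROPY GROWTH}\label{main}

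\begin{theor}
Let $d\ge2$, let $(f_N)_{N\ge0}$ be a nondecreasing concave sequence, and put
$s=\lim f_N/N$. The $d$-level chain has a pure translation-invariant state with
\[
S_N=f_N+O(1)
\]
if and only if either $f_N$ is bounded, or $s<\log d$ and $f_N-sN$ is
unbounded.
\end{theor}

We first prove necessity. For sufficiency, we realize the sublinear part of
$f$ in Sec.~\ref{queue}, and turn an arbitrary ergodic state into a pure one in
Sec.~\ref{purif}. Both steps add a slowly diverging term to the entropy. These
terms are known up to $O(1)$, and are compensated in Sec.~\ref{finish}.

\subsection{The two restrictions}

Let $\omega$ be pure and invariant, with entropy density $s$. If $s=\log d$,
then $S_N=N\log d$ for all $N$, and $\omega$ is the trace, which is not pure.
It remains to show that $S_N$ is bounded if $C=\sup_N(S_N-sN)$ is finite.

Let $\Delta=[1,N]$ and $\Lambda=[1-n,N+n]$. By subadditivity, the mutual
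information satisfies
\begin{equation}\label{mi}
I(\Delta:\Lambda\setminus\Delta)\le S_N+2S_n-S_{N+2n}\le3C.
\end{equation}
The GNS space factorizes as $\mathbb C^{d^N}\otimes\mathcal H'$, and the algebra
of $\Delta^c$ acts irreducibly on $\mathcal H'$. Write the Schmidt
decomposition $\Omega=\sum_i\sqrt{\lambda_i}\,e_i\otimes e_i'$, and add an
ancilla $\mathbb C^{d^N}$ in the state $e_1$. By Kadison's transitivity
theorem,\cite{KR} any unitary can be matched on a finite-dimensional subspace
by a unitary from an irreducibly acting unital $C^*$ algebra. So there is a
unitary in the algebra of $\Delta^c$ and the ancilla that sends
$e_i'\otimes e_1$ to $e_1'\otimes e_i$. After it acts, $\Delta$ and the ancilla
share a pure state with mutual information $2S_N$. This unitary is a norm limit
of local ones, so monotonicity of the mutual information gives
$\liminf_nI(\Delta:\Lambda\setminus\Delta)\ge2S_N$. With \eqref{mi} we get
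$2S_N\le3C$, which proves necessity.

\subsection{Prescribed sublinear growth}\label{queue}

A nondecreasing concave sequence $G$ with $G(N)/N\to0$ can be written as
\begin{equation}\label{kinks}
G(N)=G(0)+\sum_{L\ge1}\big(2G(L)-G(L-1)-G(L+1)\big)\min(N,L),
\end{equation}
with nonnegative summable coefficients. Each term will be produced by Bell
pairs of a suitable length.

\begin{lemma}\label{sub}
For every such $G$ and every scale sequence $R$, there are numbers
$t_j\in[0,1/e]$ and a pure invariant state $\beta$ of the $9$-level chain with
\[
S_N(\beta)=G(N)+\sum_{j:R_j\le N}t_j+O(1).
\]
\end{lemma}

\begin{proof}
\emph{Choice of the weights.} Write the coefficients in \eqref{kinks} as
$\mu_L\log4$. Setting to zero all $\mu_L<L^{-3}$, and finitely many others,
changes $G$ by $O(1)$. We may thus assume that $\sum\mu_L\le1/8$, and that
$r(L)=L-\lceil\log_4(1/\mu_L)\rceil\ge1$ whenever $\mu_L>0$. Put
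\[
q_r=\sum_{L:\,r(L)=r}\mu_L,\qquad c_r=r+\log_4(1/q_r),
\]
omitting from now on those $r$ with $q_r=0$. If $r(L)=r$, then
$4^{r-L}\le\mu_L<4^{r-L+1}$. For the least such $L$, say $L_r$, this gives
$|c_r-L_r|\le2$ and $\sum_{r(L)=r}\mu_L(L-L_r)\le2q_r$. Consequently
\begin{equation}\label{Gq}
G(N)=\log4\sum_rq_r\min(N,c_r)+O(1).
\end{equation}

\emph{The process.} Let $\delta_r=1/R_r\le2^{-r-1}$. Take a stationary
concatenation of independent words $\tO$ and $\tO\tU^r\tF^n\tD^r$
($r,n\ge1$), in which the latter word has frequency
$q_r\delta_r^2(1-\delta_r)^{n-1}$ per site and the word $\tO$ fills the
remaining space. We call $r$ the lag. A site has type $\tF$ and lag $r$ with
probability $q_r$, and type $\tO$ with probability
$\pi_0=1-\sum q_r(1+2r\delta_r)\ge3/4$.

Each site of type $\tU$ or $\tF$ carries an independent fair \emph{in-bit}.
Each site of type $\tF$ or $\tD$ carries an \emph{out-bit}, equal to the in-bit
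$r$ sites to its left. In other words, the bits pass through a
first-in-first-out queue, which is empty at every $\tO$. Let $Y_x$ consist of
the type and the bits of site $x$; there are nine letters. The law of $Y$ is
invariant under reflection combined with the exchange of $\tU$ with $\tD$ and
of in-bits with out-bits. The current word, with its bits and the position in
it, is an irreducible aperiodic Markov chain. So $\beta=\omega[Y]$ is pure by
Lemma~\ref{pure}(c).

Let $\Lambda=[1,N]$. Let $A$ consist of the type of site $1$ and the content of
the queue before it, and let $B$ consist of the type of site $N$ and the
content of the queue after it. Since $n$ is geometric, $Y_{\le0}$ and
$Y_{\ge1}$ are independent given $A$, and the mirror statement holds for $B$.
Thus $Y_\Lambda$ and $Y_{\Lambda^c}$ are independent given $(A,B)$. Both queue
contents are functions of $Y_{\Lambda^c}$. We distinguish three events:
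\[
E_1:\ \text{all types in $\Lambda$ are }\tF;\qquad
E_2:\ \Lambda\text{ contains an }\tO;\qquad E_3:\ \text{neither}.
\]
Pinch $\rho_\Lambda$ according to these events and the types of the two end
sites. This changes the entropy by at most $\log48$. If $Z$ consists of $A$,
$B$, and the index of the event, the pinched state is
\[
\sum_z\Prob(Z=z)\,|\psi_z\rangle\langle\psi_z|,\qquad
\psi_z=\sum_y\Prob(Y_\Lambda=y\mid Z=z)^{1/2}|y\rangle .
\]
It is a direct sum $X_1\oplus X_2\oplus X_3$ over the three events, and we
compute each $S(X_i)$.

\emph{The first block.} We have $X_1=\sum_rw_r\gamma_r$ with
$w_r=q_r(1-\delta_r)^{N-1}$. Here $\gamma_r$ is the state of $2N$ qubits in
which the in-qubit of $x$ and the out-qubit of $x+r$ form a Bell pair whenever
both sites are in $\Lambda$, and the other qubits are maximally mixed. It is a
normalized projection of rank $4^{\min(N,r)}$. In every nontrivial Pauli string
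in the expansion of $\gamma_r$, the leftmost out-qubit acted on lies exactly
$r$ sites to the right of the leftmost in-qubit acted on. Hence
$\Tr\gamma_r\gamma_{r'}=4^{-N}$ for $r\ne r'$.

Put $x_r=4^{-N}+q_r4^{-\min(N,r)}$. Jensen's inequality gives
\[
S(X_1)\ge-\sum_rw_r\log\Tr(\gamma_rX_1)\ge-\sum_rw_r\log x_r .
\]
For the upper bound, let $X'=4^{-N}1+\sum_rq_r\gamma_r$, which has trace at
most $2$. Klein's inequality and operator monotonicity of the logarithm give
\[
S(X_1)\le2-\Tr X_1\log X'\le2-\sum_rw_r\log x_r .
\]
Since $-\log x_r$ is within $\log2$ of $\min(N,c_r)\log4$, we obtain
\begin{equation}\label{X1}
S(X_1)=\log4\sum_rw_r\min(N,c_r)+O(1).
\end{equation}

\emph{The second block.} On $E_2$, both $A$ and $B$ can be read from
$Y_\Lambda$, so the vectors $\psi_z$ are orthonormal. Therefore
$S(X_2)=\sum\eta(p_{\alpha\alpha'})$, where
$p_{\alpha\alpha'}=\Prob(A=\alpha,B=\alpha',E_2)$. Let $a_\alpha$ and
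$b_{\alpha'}$ be the marginals of $p$. Decomposing by the first and the last
$\tO$ in $\Lambda$, we find
\begin{align*}
p_{\alpha\alpha'}=\sum_{1\le i\le j\le N}&\Prob(A=\alpha,\text{ first $\tO$ at }i)\,
\Prob(Y_j=\tO\mid Y_i=\tO)\\[-1ex]
&\times\Prob(B=\alpha',\text{ no $\tO$ in }(j,N]\mid Y_j=\tO)
\;\le\;a_\alpha b_{\alpha'}/\pi_0 .
\end{align*}
It follows that $\sum p_{\alpha\alpha'}\log(a_\alpha b_{\alpha'}/p_{\alpha\alpha'})$
lies in $[\log\pi_0,1]$. By reflection symmetry,
$S(X_2)=2\sum\eta(a_\alpha)+O(1)$.

The probability that $A$ has type $\tU$ or $\tD$ and queue length $j$ is at
most $2\sum_{r\ge j}q_r\delta_r\le2^{-j}$. So, by \eqref{eta}, the values
$\alpha$ of type other than $\tF$ contribute $O(1)$. For each of the $2^r$
values of type $\tF$ and queue length $r$ we have $a_\alpha=2^{-r}v_r$, where
\[
v_r=q_r\big(1-(1-\delta_r)^{\max(N-r-1,0)}\big),\qquad
0\le q_r-w_r-v_r\le r\delta_rq_r .
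\]
Using \eqref{eta} again, and $\sum r\delta_rq_rc_r<\infty$, we get
\begin{equation}\label{X2}
S(X_2)=\sum_r(q_r-w_r)\big(c_r\log4+\log(1/q_r)\big)+O(1).
\end{equation}

\emph{The third block.} On $E_3$, the interval lies inside one word, and it
starts with $\tU$ or ends with $\tD$. For lag $r$ this has probability at most
$2rq_r\delta_r\le r2^{-r}$, and $Z$ then takes at most $16\cdot4^{r+1}$ values.
Hence $S(X_3)=O(1)$.

Finally, $(q_r-w_r)(c_r-\min(N,c_r))\le\delta_rq_rc_r^2$, which is summable
because $q_rc_r^2\le2r^2+1$. Adding \eqref{X1} and \eqref{X2} thus gives
\[
S_N(\beta)=\log4\sum_rq_r\min(N,c_r)
+\sum_r\eta(q_r)\big(1-(1-\delta_r)^{N-1}\big)+O(1).
\]
By \eqref{Gq} and \eqref{scale}, the lemma holds with $t_r=\eta(q_r)$.
\end{proof}

\subsection{Making an ergodic state pure}\label{purif}

We now place the spins of $\varphi$ at mean distance $m$ from each other. Their
displacement will be a sum of infinitely many bits, which are renewed on
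longer and longer scales.

\begin{lemma}\label{dil}
Let $\varphi$ be an ergodic invariant state of a $Q$-level chain, let $m\ge3$,
and let $R$ be a scale sequence. There is a pure invariant state $\omega$, made
of at most $36mQ$ cells of size $m$, with
\[
S_N(\omega)=\E\,S_{M_N}(\varphi)+J_R(N)\log4+O(1).
\]
Here the $M_N$ are random integers such that $\E M_N=N/m$,
$\E|M_N-N/m|\le J_R(N)+O(1)$, and $N/2\le mM_N\le2N$ for large $N$.
\end{lemma}

\begin{proof}
\emph{The process.} Put $\epsilon_k=1/R_k$ for $k\ge1$, and
$\epsilon_0=1-\sum_{k\ge1}\epsilon_k\ge1/2$. Let $\mathcal S\subset\Z$ be the
stationary renewal process whose gaps equal $2m+k$ with probability
$\epsilon_k$. The gaps have exponential tails and are aperiodic, so
$\mathcal S$ has a trivial two-sided tail. Its points are called
\emph{markers}. A marker has \emph{level} $k$ if the gap to its right is
$2m+k$. The interval between two successive markers of level $k$ is a
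\emph{$k$-stretch}. Give every stretch an independent fair bit, and let
$b_k(x)$ be the bit of the $k$-stretch containing $x+\frac12$. A marker $x$ of
level $k$ \emph{displays} the pair $(b_k(x-1),b_k(x))$, its old and its new
bit. Let $\zeta_x$ be the new bit minus the old bit at markers, and zero
elsewhere.

Choose $u_0\in\{0,\dots,m-1\}$ uniformly and independently, and define the
phases $u_x\in\{0,\dots,m-1\}$ by $u_x\equiv u_{x-1}+1+\zeta_x\pmod m$. Every
$u_x$ is uniform and independent of the markers and bits. Let $Y_x$ consist of
$u_x$ and the displayed pair, if there is one. This is a stationary process.
Call $Y_x$ occupied if $u_x<1+\zeta_x$, that is, if the phase completes a turn
at $x$. We take $\omega=\omega[Y,\varphi]$ and $M_N=M_{[1,N]}$. Then
\begin{equation}\label{count}
mM_N=N+u_0-u_N+\sum_{x=1}^N\zeta_x,\qquad
\sum_{x=1}^N\zeta_x=\sum_{k\ge0}\big(b_k(N)-b_k(0)\big).
\end{equation}
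The $k$th term of the last sum has mean zero, and is nonzero with probability
at most $\min(1,N\epsilon_k)$. Also, $[1,N]$ contains at most $N/6+1$ markers.
This proves the claims about $M_N$.

Markers are at least $2m$ apart, so successive occupied sites are at distance
$m-1$, $m$, or $m+1$. Take the basis vectors of occupied letters as heads. A
cell is determined by its length, its first phase ($0$ or $1$), the position
and pair of at most one marker, and a basis vector of $\mathbb C^Q$. There are
at most $6(4m+5)Q\le36mQ$ cells.

To see that $Y$ is rigid, let $x_-$ be the last marker to the left of
$\Lambda=[1,N]$. The levels of all other markers outside $\Lambda$ can be read
from $Y_{\Lambda^c}$. Hence $Y_{\Lambda^c}$ determines $b_k(x_--1)$ and
$b_k(N)$ for all $k$. It also determines $\zeta_{x_-}$, $u_0$, and $u_N$, and
therefore $M_N$, by \eqref{count}.

\emph{Entropy.} Call the markers in $\Lambda$, except for the last one,
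\emph{inner}. Their levels can be read from $Y_\Lambda$; let $\mathcal K$ be
the set of these levels. For $k\in\mathcal K$, let $Z_k$ consist of the old bit
of the first and the new bit of the last inner marker of level $k$. Let $Z'$
consist of $u_0$ and the positions and pairs of the first and last markers in
$\Lambda$, if there are any. Then
$Z=(Z',\mathcal K,(Z_k)_{k\in\mathcal K})$ is a function of $Y_\Lambda$, and it
determines $M_N$ and $u_N$.

Given $Z$, the words $Y_\Lambda$ and $Y_{\Lambda^c}$ are independent. Indeed,
by the renewal property, the markers outside $\Lambda$ depend on those inside
only through the first and the last one. The only bits displayed both by an
inner marker and by another marker are those in the $Z_k$. The set
$\mathcal K$ tells which stretches pass over all inner markers. Finally, the
phases outside are computed from $u_0$, $u_N$, and the pairs displayed outside.

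Pinching $\rho_\Lambda$ according to $Z$ therefore gives
$\bigoplus_z\Prob(Z=z)V_z\varphi_{M_N}V_z^*$, with isometries
$V_z=\sum_y\Prob(Y_\Lambda=y\mid Z=z)^{1/2}\iota_y$. This bounds $S_N(\omega)$
from above. The Holevo bound, applied to the ensemble
$V_\Lambda\varphi_{M_N}V_\Lambda^*$ and the measurement of $Z$, bounds it from
below. Together,
\begin{equation}\label{sandwich}
H(Z)-H(Z\mid Y_{\Lambda^c})\le S_N(\omega)-\E\,S_{M_N}(\varphi)\le H(Z).
\end{equation}

The exponential tails give $H(Z')=O(1)$. Put $p_k=\Prob(k\in\mathcal K)$.
Clearly $p_k\le N\epsilon_k$. By Wald's identity, the first gap of length
$2m+k$ starting at a positive site ends, on average, before $C/\epsilon_k$,
with $C$ independent of $k$. So $1-p_k\le C/(N\epsilon_k)$ by Markov's
inequality. Now \eqref{scale} yields $H(\mathcal K)=O(1)$ and
$\E|\mathcal K|=J_R(N)+O(1)$. Given $\mathcal S$, the $Z_k$ are independent
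pairs of fair bits. Hence $H(Z)=J_R(N)\log4+O(1)$.

On the other hand, $Y_{\Lambda^c}$ and $Z'$ determine the levels and pairs of
all markers that are not inner. The nearest of these markers of level $k$
display the two bits of $Z_k$. Thus
$H(Z\mid Y_{\Lambda^c})\le H(Z')+H(\mathcal K)=O(1)$, and \eqref{sandwich}
gives the entropy formula.

\emph{Purity.} Now let $\Lambda=[-n,n]$. Let $a$ be supported in an interval
$\Delta_0$, and put $A=V_{\Delta_0}^*aV_{\Delta_0}$. This is a bounded function
of $Y$ with values in a fixed local algebra of the $Q$-level chain. By
\eqref{key} and Lemma~\ref{pure}(b), it suffices to show that
\begin{equation}\label{goal}
\E\,\big\|\E[\tau^L(A)\mid Y_{\Lambda^c}]-\E\varphi(A)\big\|_\varphi\to0
\qquad(n\to\infty).
\end{equation}
Replacing $A$ by $A'$ changes the left side by at most $2\E\|A-A'\|$. So we may
assume that $A$ depends only on $Y_\Delta$, for some
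$\Delta=[-l,l]\supset\Delta_0$. After absorbing a translation into $A$, we may
also assume that $L$ counts the occupied sites in $[-n,-l-1]$. Then $A=A(W,u)$,
where $W$ lists the markers in $\Delta$ with their pairs, and $u=u_{-l-1}$. As
in \eqref{count},
\[
mL+u=u_{-n-1}+n-l+\sum_k\big(b_k(-l-1)-b_k(-n-1)\big).
\]

Condition on $\mathcal G=(\mathcal S,Y_{\Lambda^c})$. The bits of the stretches
with both ends in $\Lambda$ remain independent and fair, since $Y_{\Lambda^c}$
is a function of $\mathcal S$, $u_{-n-1}$, and the other bits. Let $\nu_n$ be
the number of these stretches that contain $[-l-\frac12,l+\frac12]$. All levels
occur on both sides of $\Delta$, so $\nu_n\to\infty$ almost surely. The
corresponding $\nu_n$ bits do not affect $W$, and each is a summand of $mL+u$.
Given $\mathcal G$ and $W$, the law of $mL+u$ is therefore a mixture of
translates of the binomial law $\mathrm{Bin}(\nu_n,\frac12)$.

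Fix $\ell$. Any such mixture is within $O(\ell m/\sqrt{\nu_n})$, in total
variation, of a mixture of uniform laws on the blocks
$\{j\ell m,\dots,(j+1)\ell m-1\}$. The average of $\tau^L(A(W,u))$ over one
block is a translate of
\[
\frac1\ell\sum_{i<\ell}\tau^i\big(\bar A(W)\big),\qquad
\bar A(W)=\frac1m\sum_{u=0}^{m-1}A(W,u).
\]
By ergodicity, this is close to $\varphi(\bar A(W))$ in $\|\cdot\|_\varphi$ for
large $\ell$, uniformly over the finitely many $W$. Letting $n\to\infty$ and
then $\ell\to\infty$, we get
\[
\E\,\big\|\E[\tau^L(A)\mid\mathcal G]-\E[\varphi(\bar A(W))\mid\mathcal G]\big\|_\varphi\to0 .
\]
With probability tending to one, all stretches displayed in $W$ have both ends
in $\Lambda$. In that case $\E[\varphi(\bar A(W))\mid\mathcal G]$ equals
$\Gamma=\E[\varphi(\bar A(W))\mid\mathcal S]$. Since $\E\Gamma=\E\varphi(A)$,
it remains to prove that $\E[\Gamma\mid Y_{\Lambda^c}]\to\E\Gamma$ in $L^1$.

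Let $\Xi_n$ consist of $\mathcal S\setminus\Lambda$, the first and last markers
in $\Lambda$, and the set $\mathcal K$ for $\Lambda$. The law of
$Y_{\Lambda^c}$ given $\mathcal S$ depends only on $\Xi_n$. Hence
$\E[\Gamma\mid Y_{\Lambda^c}]=\E[\E[\Gamma\mid\Xi_n]\mid Y_{\Lambda^c}]$. Fix
$l'$. With probability tending to one, every gap length that occurs in a gap
meeting $[-l',l']$ also occurs in $\Lambda$ away from $[-l',l']$. So $\Xi_n$
coincides with a function of $\mathcal S\setminus[-l',l']$ with probability
tending to one, and
\[
\limsup_n\E\big|\E[\Gamma\mid\Xi_n]-\E\Gamma\big|\le
\E\big|\E[\Gamma\mid\mathcal S\setminus[-l',l']]-\E\Gamma\big| .
\]
The right side vanishes as $l'\to\infty$, because $\mathcal S$ has a trivial
two-sided tail. This proves \eqref{goal}.
\end{proof}

\subsection{Completion of the proof}\label{finish}

A bounded $f$ is realized by a pure product state. Suppose then that $s<\log d$
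and that $g(N)=f_N-sN$ is unbounded. By \eqref{kinks},
\[
g(N)=g(0)+\sum_L\mu_L\min(N,L),\qquad
\mu_L\ge0,\quad\sum_L\mu_L<\infty,\quad\sum_LL\mu_L=\infty .
\]
Fix $\theta\in(s,\log d)$. Choose $m\ge3$ so large that Lemma~\ref{recode}
applies and $Q=9\lceil e^{sm}\rceil$ satisfies $36mQ\le e^{\theta m}$. Let
$\sigma$ be a density matrix of dimension $\lceil e^{sm}\rceil$ with entropy
$sm$.

We first set aside a slowly growing part of $g$. Put $R_0=0$, and choose a
scale sequence $R$ growing so fast that, for all $j\ge1$,
\begin{equation}\label{choice}
\sum_{R_{j-1}<L\le R_j}L\mu_L\ge\log4,\qquad
j\sum_{L\ge R_j/2}\mu_L\le1 .
\end{equation}
Choose $\kappa_L\in[0,\mu_L]$ such that $\sum L\kappa_L=\log4$ over each range
$R_{j-1}<L\le R_j$. This range contributes exactly $\log4$ to
$\sum\kappa_L\min(N,L)$ if $R_j\le N$, and otherwise at most
$\min(1,N/R_{j-1})\log4$. Hence
\begin{equation}\label{split}
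g(N)=g_1(N)+J_R(N)\log4+O(1),\qquad
g_1(t)=\sum_L(\mu_L-\kappa_L)\min(t,L).
\end{equation}

Apply Lemma~\ref{sub} to $G(M)=g_1(mM)$ and $R$. It gives a state $\beta$ with
$S_M(\beta)=g_1(mM)+T(M)+O(1)$, where $T(M)=\sum_{R_j\le M}t_j$. Let $R'$ be
the subsequence of those $R_j$ at which the integer part of
$\sum_{i\le j}(1-t_i/\log4)$ increases. The summands lie in $[\frac12,1]$, so
$R'$ is an infinite scale sequence, and
\begin{equation}\label{topup}
T(N)+J_{R'}(N)\log4=J_R(N)\log4+O(1).
\end{equation}

Now apply Lemma~\ref{dil} to $R'$ and the ergodic state
$\varphi=\sigma^{\otimes\Z}\otimes\beta$. We obtain a pure invariant state with
\[
S_N(\omega)=sN+\E\,g_1(mM_N)+\E\,T(M_N)+J_{R'}(N)\log4+O(1).
\]
The ratio $M_N/N$ stays between two positive constants for large $N$, so
$T(M_N)=T(N)+O(1)$. The slope of $g_1$ on $[N/2,\infty)$ is at most
$\sum_{L\ge N/2}\mu_L$. Therefore, by \eqref{choice} with $j=J_R(N)$,
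\[
|\E\,g_1(mM_N)-g_1(N)|\le m\big(J_R(N)+O(1)\big)\sum_{L\ge N/2}\mu_L=O(1).
\]
With \eqref{split} and \eqref{topup}, this gives $S_N(\omega)=f_N+O(1)$.
Lemma~\ref{recode} transfers the state to the $d$-level chain, and the theorem
is proved.\qed

\medskip
Taking $f_N=sN+\log(N+1)$, we see that every density $s\in[0,\log d)$ occurs.
Consequently an arbitrary sequence $f_N$, concave or not, is eventually
dominated by the entropy of some pure invariant state if and only if
$\limsup f_N/N<\log d$. This is the optimal form of the theorem of
Ref.~\citeonline{FZ}.

\subsection{A ground state with positive entropy density}

Let $d\ge3$. Regard the letter $0$ as an empty site and $1,\dots,d-1$ as colors.
For words of equal length, write $x\sim y$ if they become equal when all zeros
are deleted. Define
\[
\rho_N=d^{-N}\sum_{x\sim y}|x\rangle\langle y|,\qquad
h=\frac12\sum_{c=1}^{d-1}\big(|0c\rangle-|c0\rangle\big)\big(\langle0c|-\langle c0|\big).
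\]
Adding the same letter to the same end of two words does not affect whether
they are equivalent. So the $\rho_N$ are consistent and define an invariant
state $\omega$. It is the state $\omega[Y,\varphi]$ for independently occupied
sites and tracial $\varphi$.

\begin{prop}
The state $\omega$ is a pure ground state of the nearest-neighbor Hamiltonian
$\sum_ih_{i,i+1}$, and
\[
S_N=\Big(1-\frac1d\Big)N\log(d-1)+\frac12\log N+O(1).
\]
\end{prop}

\begin{proof}
For an equivalence class $C$, let $\psi_C=|C|^{-1/2}\sum_{x\in C}|x\rangle$.
Then $\rho_N=\sum_Cd^{-N}|C|\,|\psi_C\rangle\langle\psi_C|$. Each $\psi_C$ is
annihilated by the positive terms $h_{i,i+1}$, so $\omega$ is a ground state.
There are $(d-1)^M$ classes with $M$ particles, each of size $\binom NM$. Hence
$S_N=H(M)+\E M\log(d-1)$, where $M$ has law $\mathrm{Bin}(N,1-1/d)$. This gives
the formula.

For purity, let $a=|w'\rangle\langle w|$ be a matrix unit on $\Delta=[1,k]$.
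Let $\Lambda=[1-n,k+n]$, and let $e=\sum_C|\psi_C\rangle\langle\psi_C|$ be the
support projection of $\rho_\Lambda$. Then $\|e-1\|_\omega=0$ and
$\|ea-\omega(a)\|_\omega^2=\omega(a^*ea)-|\omega(a)|^2$. By
Lemma~\ref{pure}(a), it suffices to show that, as $n\to\infty$,
$\omega(a^*ea)$ tends to $d^{-2k}$ if $w\sim w'$, and to zero otherwise.

Let $n(C,C')$ count the words of $C'$ that equal $w'$ on $\Delta$ and fall into
$C$ when $w'$ is replaced by $w$. Then
\[
\omega(a^*ea)=d^{-|\Lambda|}\sum_{C,C'}\frac{n(C,C')^2}{|C'|}.
\]
Choose a word $X$ on $\Lambda$ uniformly, and choose $X'$ uniformly in its
class. The last expression is the probability that $X_\Delta=X'_\Delta=w'$ and
that the two words are still equivalent after $w'$ is replaced by $w$ in both.

Given the particle number $M$, the two sets of occupied sites are independent
uniform $M$-subsets of $\Lambda$. The common color sequence $c_1\dots c_M$ is
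uniform and independent of them. Let $L$ and $L'$ be the numbers of particles
to the left of $\Delta$ in $X$ and $X'$. Given $M$, they are independent
hypergeometric variables, and $M/|\Lambda|\to1-1/d$ in probability. Therefore
$|L-L'|\to\infty$ in probability, and the occupations of the sites of $\Delta$
in the two words become independent. When $|L-L'|\ge k$, the colors seen in
$\Delta$ come from disjoint parts of the color sequence. Hence
$\Prob(X_\Delta=X'_\Delta=w')\to d^{-2k}$. This settles the case $w\sim w'$, in
which the replacement preserves equivalence.

Suppose that $w\not\sim w'$, and, by symmetry, that $L'\ge L+k$. If $w$ and
$w'$ have the same number of particles, the two replacements alter disjoint
parts of the color sequence, so the results differ. Otherwise let $t\ne0$ be
the particle number of $w'$ minus that of $w$. The results can agree only if
$c_p=c_{p+t}$ for all $L+k<p\le L'$. Given the positions, this has probability
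at most $(d-1)^{-(L'-L-k)}$, which tends to zero in probability because
$d\ge3$.
\end{proof}

\subsection*{Conclusion and Outlook}

The entropy of a translation-invariant pure state can follow, up to a bounded
error, any nondecreasing concave sequence that obeys the two restrictions of
the theorem. In particular, every concave sublinear growth is matched, and
positive densities arbitrarily close to $\log2$ occur on the spin-$\frac12$
chain. Taking a product of parallel chains gives pure invariant states of any
density below $\log d$ on higher-dimensional cubic lattices as well.

Theorem 2.2 of Ref.~\citeonline{LvL} states that, in the GNS representation of a
translation-invariant pure state, the von Neumann algebras of the two
half-chains are each other's commutants if and only if $s=0$. Our states with
$s>0$ therefore disprove half-chain Haag duality too, and the general claims
of Refs.~\citeonline{KMSW}, \citeonline{Mo1}, and \citeonline{Mo2} on duality
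and on the entropy density cannot hold as stated.

The Hamiltonian of the Proposition has many other ground states, such as the
empty chain. We do not know whether the unique ground state of a
translation-invariant finite-range interaction can have positive entropy
density. Nor have we determined which sequences $S_N$ occur exactly, without
the bounded error.

\end{document}
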